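# The sharp lifespan of small solutions to 1-D nonlinear Klein–Gordon equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the quasilinear Klein–Gordon equation on the line with compactly supported data of size $\varepsilon$, J.-M. Delort proved that $\liminf\varepsilon^2\ln T_\varepsilon\ge A$, where $T_\varepsilon$ is the lifespan and $A$ is explicit. We show that this constant is sharp. For every nonlinearity, either all small solutions are global and decay, or every nontrivial one ceases to be smooth and small at time $\exp((A+o(1))/\varepsilon^2)$. The limit $\varepsilon^2\ln T_\varepsilon\to A$ is established for $\partial_t^2u-\partial_x^2u+u=P(\partial_tu,\partial_xu)+f(u)$, with $P$ an arbitrary cubic form and $f$ analytic. It also holds for a suitable extension of every germ of a nonlinearity.

## §1. Introduction and main results

Our subject is the Cauchy problem in $[0,\infty)\times\mathbb R$

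$$
\partial_t^2u-\partial_x^2u+u=F,\qquad (u,\partial_tu)|_{t=0}=(\varepsilon u_0,\varepsilon u_1).\tag{1.1}
$$

Here $\varepsilon>0$ is small, and $u_0,u_1\in C_0^\infty$ are real, not both zero, and supported in $[-M,M]$ with $M\ge1$. The nonlinearity is

$$
F=F_0(u,\partial u)+F_1(u,\partial u)u_{tx}+F_2(u,\partial u)u_{xx},\tag{1.2}
$$

where the $F_j\in C^\infty(\mathbb R^3)$ are real and vanish at the origin, $F_0$ to second order. The lifespan $T_\varepsilon$ is the supremum of the times up to which there is a smooth solution along which the equation is strictly hyperbolic.

In two or more space dimensions, small solutions of the analogous problem are global [9, 12, 14]. On the line, the bound $T_\varepsilon\ge e^{c/\varepsilon^2}$ was obtained in [11] for semilinear equations. Delort [1] proved for all $F$ as in (1.2) that

$$
\liminf_{\varepsilon\to0}\varepsilon^2\ln T_\varepsilon\ge A,\tag{1.3}
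$$

where $A$ is the blowup time of the equation for the leading amplitude. Lower bounds for less localized data are given in [6, 7].

Under Delort's null condition the solution is global [2]; see also [10, 16]. Sunagawa [17] proved the same for cubic semilinear terms of dissipative type. In the opposite direction, the examples of Yordanov (see [5, §7.8]) and of Keel and Tao [8] show that the order $e^{C/\varepsilon^2}$ cannot be improved. They rest on integral inequalities for special equations and data, and do not give the constant.

Two questions remain. Is $A$ the true constant? Are the null and dissipative structures necessary for small solutions to stay small? To our knowledge both have been open. For 3-D wave equations, a sharp limit of this kind is proved by Ding, Witt and Yin [3], whose strategy we adapt.

To write down $A$, put $\omega(y)=(\omega_0,\omega_1)=(\cosh y,-\sinh y)$. A plane wave $U(\omega_0t+\omega_1x)$ solves the equation in (1.1) if and only if

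$$
U''+U=F_0+(\omega_0\omega_1F_1+\omega_1^2F_2)U'',\qquad F_j=F_j(U,\omega U').\tag{1.4}
$$

Near the origin this reads $U''+U=h_y(U,U')$. Let $h_{jk}(y)$ be the Taylor coefficient of $U^j(U')^k$ in $h_y$, and set

$$
\kappa(y)=\tfrac14\big(h_{21}+3h_{03}+h_{11}(h_{20}+h_{02})\big),\qquad
a(y)=\frac{|\omega_0\hat u_0(\omega_1)-i\hat u_1(\omega_1)|}{\sqrt{2\pi}},
$$

where $\hat u(\xi)=\int e^{-ix\xi}u\,dx$. In this notation the null condition is $\kappa\equiv0$, and

$$
A^{-1}=\sup_{y\in\mathbb R}\kappa(y)a(y)^2.\tag{1.5}
$$

The function $\kappa$ is a polynomial in $\omega$, while $a^2$ is real-analytic, rapidly decreasing in $\omega$, and not identically zero. So $A<\infty$ exactly when $\kappa$ is positive somewhere. In that case $\kappa a^2$ has finitely many maximum points.

For $\eta>0$, let $T_\varepsilon(\eta)$ be the supremum of the $T<T_\varepsilon$ such that $|u|+|\partial u|\le\eta$ on $[0,T]\times\mathbb R$. We prove two theorems.

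**Theorem 1.1.** *Let $F$ be as in (1.2).*

*(i) If $\kappa\le0$ on $\mathbb R$, then for small $\varepsilon$ one has $T_\varepsilon=\infty$ and $|u|+|\partial u|\le C\varepsilon(1+t)^{-1/2}$.*

*(ii) Otherwise there is $\eta_0>0$, independent of $\varepsilon$, such that*

$$
\lim_{\varepsilon\to0}\varepsilon^2\ln T_\varepsilon(\eta)=A\qquad\text{for all }0<\eta\le\eta_0 .
$$

**Theorem 1.2.** *Let $A<\infty$.*

*(a) If $F=P(u_t,u_x)+f(u)$, where $P$ is a cubic form and $f=O(u^2)$ is real-analytic on $\mathbb R$, then*

$$
\lim_{\varepsilon\to0}\varepsilon^2\ln T_\varepsilon=A.\tag{1.6}
$$

*(b) For arbitrary $F$ and $(u_0,u_1)$, there is a nonlinearity $\tilde F$ of the form (1.2), equal to $F$ for small $(u,\partial u)$, for which (1.6) holds.*

**Remark 1.1.** In case (a), with $\langle\xi\rangle=\sqrt{1+\xi^2}$,

$$
A^{-1}=\frac3{8\pi}\sup_\xi P(\langle\xi\rangle,\xi)\,\big|\langle\xi\rangle\hat u_0(\xi)-i\hat u_1(\xi)\big|^2 .
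$$

Thus small solutions are global if $P\le0$ on the forward cone, and otherwise all nontrivial ones blow up. The second alternative covers $F=u_t^3$ and Yordanov's $F=u_t^2u_x$, with no sign condition on the data.

**Remark 1.2.** One cannot replace $T_\varepsilon(\eta)$ by $T_\varepsilon$ in Theorem 1.1(ii). Cutting off a semilinear $F$ away from the origin leaves $A$ unchanged and makes all solutions global. By Theorem 1.2(b), however, (1.3) is for every germ of $F$ the best bound determined by that germ.

The argument of [3] has two parts. The explicit solution of a slow-time profile equation predicts the constant and selects a characteristic. Blowup of the exact solution is then forced by an ordinary differential equation in a thin region around that characteristic. We follow this plan with timelike rays in place of characteristics.

Two new difficulties occur. First, the solution oscillates, so no Riccati inequality is available, and it must be followed from size $\varepsilon t^{-1/2}$ up to size one. We show that meanwhile it stays almost constant across the rays. Second, some plane waves do not blow up, and we cannot compute the phase on the selected ray. A winding argument shows that every phase occurs on a neighboring ray.

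We also use hyperbolic coordinates [9] with the weight of [2], normal forms [14], and modified energies (compare [7]). Closing a very high order estimate by means of a constant independent of the order is a device from stable blowup theory, for instance [13]. For stable ODE-type blowup of other wave equations, see [15].

Throughout, $\|\cdot\|$ is the norm of $L^2(\mathbb R_y)$. Unless indicated otherwise, $C$, $c$ and the constants in $O(\cdot)$ depend only on $F,u_0,u_1$. We freely use the local theory of quasilinear hyperbolic equations: existence, uniqueness, finite propagation speed, continuation and continuous dependence.

## §2. The lower bound on the lifespan and proof of Theorem 1.1

Put $t+2M=\tau\cosh y$, $x=\tau\sinh y$ and $D=\tau^{-1}\partial_y$. Then

$$
\partial_t=\omega_0\partial_\tau+\omega_1D,\qquad \partial_x=\omega_1\partial_\tau+\omega_0D,\qquad \partial_t^2-\partial_x^2=\partial_\tau^2+\tau^{-1}\partial_\tau-D^2,
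$$

and $u$ is supported in $|y|\le\ln\tau$. Let

$$
\rho=(\cosh y)^{-4},\qquad u=\rho v,\qquad V=(v,p,q)=(v,\partial_\tau v,Dv),\qquad V_j=(v_j,p_j,q_j)=\partial_y^jV .
$$

Solving (1.1) for $\partial_\tau^2v$ gives, for small $V$,

$$
\begin{aligned}
&\partial_\tau v=p,\qquad \partial_\tau q=Dp-\tau^{-1}q,\\
&\partial_\tau p=Dq-v-\frac p\tau+\frac{2\rho'}{\rho}\frac q\tau+\frac{\rho''}{\rho}\frac v{\tau^2}+G_0+G_1Dp+G_2Dq .
\end{aligned}\tag{2.1}
$$

The $G_j$ are smooth functions of $(y,\tau^{-1},V)$ with $G_0=O(|V|^2)$ and $G_1,G_2=O(|V|)$. They and all their derivatives are $O(\rho\cosh^3y)=O(1/\cosh y)$. Moreover $G_0(y,0,v,p,0)=\rho^{-1}h_y(\rho v,\rho p)$.

In the variable $\zeta=\rho^{-1}(U-iU')$, equation (1.4) has linear part $\zeta'=i\zeta$. A polynomial substitution $z=\zeta+O(|\zeta|^2)$ removes all monomials of degree two and three except $|\zeta|^2\zeta$, and leads to

$$
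z'=iz+\lambda(y)|z|^2z+R(y,z),\qquad R=O(|z|^4).\tag{2.2}
$$

All coefficients are bounded together with their $y$-derivatives. The formula for the first Lyapunov coefficient [4, (3.4.11)] states that

$$
k:=2\operatorname{Re}\lambda=\rho^2\kappa .
$$

Note that $k(y)\to0$ as $|y|\to\infty$.

Apply the same substitution to $\zeta=v-i\big(p+\frac v{2\tau}\big)$. Then (2.1) yields

$$
\partial_\tau z=\Big(i-\frac1{2\tau}\Big)z+\lambda|z|^2z+R(y,z)+e.\tag{2.3}
$$

Here $e$ is a combination, with smooth bounded coefficients, of

$$
D^2v,\qquad \tau^{-1}Dv,\qquad \tau^{-2}v,\qquad V\otimes DV,\qquad \tau^{-1}V\otimes V.\tag{2.4}
$$

The profile and the slow time are

$$
Z=\varepsilon^{-1}\tau^{1/2}e^{-i\tau}z,\qquad s=\varepsilon^2\ln(\tau/\tau_1),
$$

where $\tau_1$ is a large constant. Moving a constant factor from the data into $\varepsilon$ does not affect the theorems, so we assume $a/\rho\le1/10$.

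By [5, §7.2], the free solution with data $(u_0,u_1)$ is the sum of a rapidly decreasing function and $\operatorname{Re}(e^{i\tau}b)$. Here $b$ is a classical symbol of order $-1/2$ supported in the light cone, and its leading term has modulus $\tau^{-1/2}a(y)$. Such a symbol vanishes to infinite order at the boundary of the cone, which absorbs every power of $\cosh y$.

For $\tau\le\tau_1$, $u/\varepsilon$ converges smoothly to this free solution. Hence, for $\varepsilon$ small depending on $\tau_1$ and $j$,

$$
\|V_j(\tau_1)\|+\|V_j(\tau_1)\|_\infty\le C_j\varepsilon\tau_1^{-1/2},\qquad |Z(\tau_1,\cdot)|=a/\rho+o(1)\le\tfrac18 .\tag{2.5}
$$

From now on, $o(1)$ denotes a quantity that tends to zero uniformly when first $\varepsilon\to0$ and then $\tau_1\to\infty$.

We begin with the profile equation.

**Lemma 2.1.** *Let $L,Q\ge1$. Let $W$ solve $\partial_sW=\lambda(y)|W|^2W$ on $[0,s_0]\times\mathbb R$, where $s_0\le S$. Assume $|W|\le2Q$ and $|\partial_y^jW(0,\cdot)|\le L^j$ for $j=0,1,2$. Then*

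$$
|\partial_y^jW|\le C_1Q(QL)^j,\qquad j=0,1,2,
$$

*where $C_1\ge2$ depends only on $\lambda$ and $S$.*

*Proof.* Let $W_0=W(0,\cdot)$ and $d=1-k|W_0|^2s$. Then $d>0$ and

$$
|W|^2=|W_0|^2/d,\qquad W=W_0\exp\Big(\lambda|W_0|^2\int_0^s d^{-1}ds'\Big).
$$

Where $d\ge1/2$, this gives $|\partial_y^jW|\le CL^j$.

Where $d<1/2$, both $k$ and $|W_0|$ are bounded below. So $d\ge cQ^{-2}$ and $W=W_0d^{-\lambda/k}$, with $\operatorname{Re}(\lambda/k)=1/2$. Since $d$ is positive on all of $\mathbb R$ and $|\partial_y^2d|\le CL^2$, Taylor's formula gives $|\partial_yd|^2\le CL^2d$. Therefore $|\partial_y^jW|\le Cd^{-1/2}(Ld^{-1/2})^j$. ∎

Let $\beta=1/40$, let $N\ge40$ be an integer, and define the following functions of $\tau$:

$$
n=\max\{1,\|Z\|_\infty\},\quad m=\varepsilon n\tau^{-1/2},\quad \gamma=m^2+\tau^{-1},\quad \Lambda=\tau^\beta n,\quad B=m\Lambda^N .
$$

Thus $|z|\le m$ and $m^2d\tau=n^2ds$. We choose a small $\delta$, then a large $N$, then a large $\tau_1$, and finally a small $\varepsilon$.

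Assume that (2.1) has a smooth solution on $[\tau_1,\tau_2]$ satisfying

$$
m\le\delta,\qquad s\le A+1,\tag{2.6}
$$

$$
\|V\|_\infty\le4m,\qquad \|V_N\|\le B,\qquad \|Z\|_\infty\le1\ \text{ for }\tau\le\varepsilon^{-1/\beta}.\tag{2.7}
$$

If $A=\infty$, the last inequality is assumed for all $\tau$. We shall improve (2.7).

If $n>1$, then $\varepsilon^{-1}\le\tau^\beta$. Treating $n=1$ and $n>1$ separately, we find

$$
\Lambda/\tau\le\tau^{2\beta-1/2}\gamma^{1/2}.\tag{2.8}
$$

In particular $\Lambda\le\tau$. The Gagliardo–Nirenberg inequality and (2.7) now give

$$
\|V_j\|_\infty\le C_Nm\Lambda^{jN/(N-1/2)}\le C_Nm(\tau^{1/N}\Lambda)^j,\qquad j\le N-1.\tag{2.9}
$$

Hence $|q|=\tau^{-1}|v_1|\le m$. Also $|(v,p)|\le2|z|$. So $\|V\|_\infty\le3m$, which improves the first bound in (2.7).

By (2.4), (2.8) and (2.9), for $j\le2$,

$$
|\partial_y^je|\le C_N\tau^{4/N}m\Lambda^j\Big(\frac{\Lambda^2}{\tau^2}+\frac{m\Lambda}\tau\Big)\le C_N\tau^{4/N+4\beta-1/2}\gamma mn^j\le\tau^{-1/4}\gamma mn^j .
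$$

Thus (2.3) becomes

$$
\partial_\tau Z=\frac{\varepsilon^2}\tau\lambda|Z|^2Z+\varepsilon^{-1}\tau^{1/2}e^{-i\tau}R(y,z)+\mathcal E,\qquad |\partial_y^j\mathcal E|\le\tau^{-1/4}\gamma n^{1+j}\quad(j\le2).\tag{2.10}
$$

In particular, almost everywhere,

$$
\partial_\tau|Z|=\Big(\frac k2+O(m)\Big)|z|^2|Z|+O(\tau^{-1/4}\gamma n).\tag{2.11}
$$

For $\tau\le\varepsilon^{-1/\beta}$, integration gives $|Z|\le\frac18+C\varepsilon^2|\ln\varepsilon|+C\tau_1^{-1/4}\le\frac14$. If $A=\infty$, then $k\le0$ and $\int m^3d\tau\le C\varepsilon^3$, so $|Z|\le\frac14$ for all $\tau$. This improves the last bound in (2.7).

When $A<\infty$, let $c_*=1/(A+1)$ and let $K$ be the compact set $\{k\ge c_*\}$.

**Lemma 2.2.** *Let $A<\infty$. Then $|Z|\le n/2$ outside $K$, the function $n$ is nondecreasing, and*

$$
\frac{dn}{d\tau}\ge\frac{c_*}4m^2n\quad\text{a.e. where }n>1,\qquad\qquad s(\tau_2)-s(\tau)\le\frac2{c_*n(\tau)^2}.\tag{2.12}
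$$

*Proof.* Suppose that $|Z|\le n/2$ outside $K$ up to some time. Where $n>1$, the maximum of $|Z|$ is then attained in $K$, and $\tau^{-1/4}\gamma\le2\varepsilon^8m^2$. The function $n$ is locally Lipschitz, so (2.11) at a maximum point gives the first inequality in (2.12). Consequently $n$ is nondecreasing and

$$
\int_{\tau_1}^\tau m^2n\,d\tau'\le A+1+\frac{4(n-1)}{c_*}\le\frac{4n}{c_*}.
$$

For $y\notin K$ we have $|z|^2|Z|\le m^2n/8$. Therefore (2.11) yields

$$
|Z|\le\frac18+\Big(\frac{c_*}{16}+C\delta+C\tau_1^{-1/4}\Big)\frac{4n}{c_*}+C\tau_1^{-1/4}n\le\frac{2n}5 .
$$

By continuity, the bound $n/2$ holds on all of $[\tau_1,\tau_2]$.

Finally, $d(n^{-2})/ds\le-c_*/2$ where $n>1$. Together with $s\le1/c_*$, this proves the second inequality in (2.12). ∎

**Lemma 2.3.** $\|V_1\|_\infty\le C\tau^{-\beta/2}m\Lambda$.

*Proof.* The component $q_1=\tau^{-1}v_2$ is covered by (2.8) and (2.9). For the other two it suffices to prove

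$$
|\partial_yZ|\le C\tau^{\beta/2}n^2.\tag{2.13}
$$

If $A=\infty$, then (2.10) gives $|\partial_\tau\partial_yZ|\le C\varepsilon^2\tau^{-1}(1+|\partial_yZ|)+2\tau^{-5/4}$, and (2.13) follows.

Let $A<\infty$. Take $C_1$ from Lemma 2.1 with $S=2/c_*$, and fix $Q$ with $Q^{\beta/2}\ge2C_1$. For $l\ge0$, let $I_l$ be the time interval on which $Q^l\le n\le Q^{l+1}$, and let $s_l$ be the slow time at its left endpoint. We claim that at this endpoint

$$
|\partial_y^jZ|\le Q^lL_l^j\quad(j=0,1,2),\qquad L_l=L_0(2C_1Q)^l .
$$

For $l=0$ this follows from (2.5), with $L_0\ge1$ independent of $\tau_1$.

Assume the claim for $l$. On $I_l$ use the unknown $Q^{-l}Z$, the time $Q^{2l}(s-s_l)$, and the norm

$$
|g|_l=\max_{j\le2}L_l^{-j}\|\partial_y^jg\|_\infty .
$$

This norm satisfies $|g\tilde g|_l\le4|g|_l|\tilde g|_l$. By (2.12), the new time is at most $S$ and $\int_{I_l}m^2d\tau\le SQ^2$.

Let $W$ solve the profile equation with the same initial value as $Q^{-l}Z$. As long as $|Q^{-l}Z-W|_l\le1$, Lemma 2.1 applies, and both functions have norm at most $C_Q$. The last two terms of (2.10), multiplied by $Q^{-l}$, then have norms at most $C_Qm^3$ and $Q^3\tau^{-1/4}\gamma$. Gronwall's inequality gives

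$$
|Q^{-l}Z-W|_l\le C_Q\big(\delta+\tau_1^{-1/4}\big)\le\tfrac12,
$$

with $C_Q$ independent of $l$.

Hence $|\partial_y^jZ|\le2C_1Q^{l+1}(QL_l)^j$ on all of $I_l$ for $j=1,2$. Since $|Z|\le Q^{l+1}$ there, the claim holds for $l+1$. Moreover, on $I_l$,

$$
|\partial_yZ|\le C(2C_1)^lQ^{2l}\le Cn^{2+\beta/2}.
$$

As $n\le\tau$, this proves (2.13). ∎

**Lemma 2.4.** $\|V_N\|\le B/2$.

*Proof.* For $1\le j\le N$ put $\vartheta=(j-1)/(N-1)$. Lemma 2.3 and the Gagliardo–Nirenberg inequality give

$$
\|V_j\|_{L^{2/\vartheta}}\le C_N\|V_1\|_\infty^{1-\vartheta}\|V_N\|^\vartheta\le C_N\tau^{-\beta(1-\vartheta)/2}m\Lambda^j .
$$

Let $\Pi$ be a product of components of $V_{j_1},\dots,V_{j_r}$ with $0\le j_i\le N$, and let $\nu=\beta/(4N)$. Hölder's inequality on $|y|\le\ln\tau$ yields

$$
\begin{aligned}
\|\Pi\|&\le C_N\tau^{-\nu}m^{r-1}B&&\text{if }\textstyle\sum j_i\le N\text{ and all }j_i<N,\\
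\|\Pi\|&\le C_Nm^{r-1}\Lambda B&&\text{if }\textstyle\sum j_i\le N+1 .
\end{aligned}\tag{2.14}
$$

By (2.8), $m\Lambda/\tau\le\tau^{-1/4}\gamma$. Every constant $C_N$ below comes with a negative power of $\tau$ and is absorbed by the choice of $\tau_1$. Hence the constants in $O(\cdot)$ do not depend on $N$.

Let $G^{(2)}(y,V)$ be the quadratic part of $G_0(y,0,V)$. Differentiating (2.1) $N$ times and using (2.14), we obtain

$$
\begin{aligned}
&\partial_\tau v_N=p_N,\qquad\partial_\tau q_N=Dp_N-\tau^{-1}q_N,\\
&\partial_\tau p_N=-v_N+D(q_N+G_1p_N+G_2q_N)+\partial_y^NG^{(2)}+r_N,
\end{aligned}\tag{2.15}
$$

where $\|r_N\|=O(\gamma B)$ and $\|\partial_y^NG^{(2)}\|=O(mB)$. Indeed, the commutators coming from $G_1$ and $G_2$ are $\tau^{-1}$ times products of the second kind in (2.14) with $r\ge2$. In the other terms, the coefficient of $V_N$ is independent of $N$, and the remaining products are of the first kind.

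Define

$$
E=\tfrac12\int\big(v_N^2+p_N^2+(1+G_2)q_N^2\big)\,dy .
$$

Since $DG_1=O(\gamma)$,

$$
E'=\int p_N\,\partial_y^NG^{(2)}\,dy+\tfrac12\int(\partial_\tau G_2)q_N^2\,dy+O(\gamma B^2).\tag{2.16}
$$

We have $q=O(\gamma)$ and $\partial_\tau V=(p,-v,0)+O(\gamma)$. So $\partial_\tau G_2$ is a linear form in $(v,p)$ up to $O(\gamma)$.

Call an expression *removable* if it equals $I'+O(\gamma B^2)$ for some $I=O(mB^2)$. We show that $E'$ is removable. Two types of integrals occur in (2.16).

(A) *Integrals of $c(y)$ times components of $V_j$, $V_l$ and $V_N$, where $j,l<N$ and $j+l\le N$.*

If one factor is a $q$-component, write $q=Dv$, and integrate by parts if that factor is $q_N$. By (2.14), the integral is at most $C_Nm(\Lambda/\tau)B^2$.

With $\zeta^\pm=v\mp ip$, the remaining integrals are combinations of

$$
I=\int c\;\partial_y^j\zeta^{\pm}\,\partial_y^l\zeta^\pm\,\partial_y^N\zeta^\pm\,dy,\qquad |I|\le C_N\tau^{-\nu}mB^2,
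$$

with three independent signs. By (2.1),

$$
\partial_\tau\zeta^\pm=\pm i\zeta^\pm+\mathcal G+\mathcal B\,DV,
$$

where $\mathcal G=O(|V|^2+|V|/\tau)$ and $\mathcal B=O(1)$ are smooth functions of $(y,\tau^{-1},V)$.

The terms with $\mathcal G$ contribute at most $C_N\tau^{-\nu}\gamma B^2$ to $I'$. Those with $\mathcal B\,DV$ contribute at most $C_Nm(\Lambda/\tau)B^2$, after one integration by parts when they arise from the third factor. Thus

$$
I'=i(\pm1\pm1\pm1)I+O(C_N\tau^{-\nu}\gamma B^2).
$$

The sum of three signs is never zero, so the total of these terms is removable.

(B) *Integrals of a linear form in $(v,p)$ times a quadratic form in $V_N$.*

Their coefficients do not depend on $N$. By complex conjugation it suffices to take the linear form $\alpha=c(y)\zeta^+$, for which

$$
\alpha=O(m),\qquad \partial_\tau\alpha=i\alpha+O(\gamma),\qquad D\alpha=O(\gamma).
$$

Write $\simeq$ for equality up to $O(\gamma B^2)$. Since $q_N=Dv_N$, we have $\int\alpha v_Nq_N\simeq0$. By (2.15),

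$$
\frac d{d\tau}\int\alpha\,(2p_Nq_N-G_1q_N^2)\simeq2i\int\alpha p_Nq_N ,
$$

so $\int\alpha p_Nq_N$ is removable.

Next let $\Gamma$ be either the identity or $(3-4D^2)^{-1}$. The latter is convolution with a constant multiple of $\tau e^{-\sqrt3\tau|y|/2}$. In this case $\Gamma$, $D\Gamma$ and $\tau\partial_\tau\Gamma$ are bounded on $L^2$, and $[\alpha,\Gamma]$ has norm $O(\gamma)$. Put

$$
I_1=\int\alpha v_N\Gamma v_N,\qquad I_2=\int\alpha p_N\Gamma v_N,\qquad I_3=\int\alpha\,(v_N\Gamma v_N+p_N\Gamma p_N+q_N\Gamma q_N).
$$

When $\Gamma$ is the identity, add $\int\alpha G_2q_N^2\simeq0$ to $I_3$, so that no derivative is lost. Then (2.15) and integration by parts give

$$
I_1'\simeq iI_1+2I_2,\qquad I_3'\simeq iI_3,\qquad I_2'\simeq iI_2+I_3-2I_1-2\int\alpha q_N\Gamma q_N .
$$

Hence $I_3$, $iI_1+2I_2$ and $3I_1+4\int\alpha q_N\Gamma q_N$ are removable.

For $\Gamma=(3-4D^2)^{-1}$, the last expression is $\simeq\int\alpha v_N^2$. Taking $\Gamma$ to be the identity then shows that $\int\alpha q_N^2$, $\int\alpha p_N^2$ and $\int\alpha v_Np_N$ are removable as well. This exhausts all quadratic forms.

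We conclude that $(E-I)'\le C\gamma B^2$ for some real $I$ with $|I|\le C\delta B^2$. On the other hand, $B=\varepsilon\tau^{N\beta-1/2}n^{N+1}$. By (2.12), and because $\gamma\le2/\tau$ when $n=1$, we have $(B^2)'\ge cN\gamma B^2$. Integrating and using (2.5),

$$
\|V_N\|^2\le\big(C_N\tau_1^{-2N\beta}+C\delta+C/N\big)B^2\le B^2/4 .\qquad∎
$$

All of (2.7) is now improved. So the solution continues, with these bounds, as long as (2.6) holds.

**Proposition 2.5.** *Let $A<\infty$. The solution exists, and the above estimates hold, up to the first time $\tau_*$ at which $\|z\|_\infty=\delta$. Moreover $\varepsilon^2\ln\tau_*\to A$.*

*Proof.* Take $\tau_2$ maximal. Let $W$ solve the profile equation with initial value $Z(\tau_1,\cdot)$. By (2.5), its blowup time is

$$
\big(\sup k|Z(\tau_1,\cdot)|^2\big)^{-1}=A+o(1).
$$

For any fixed $Q'$, (2.10) and Gronwall's inequality give $\|Z-W\|_\infty=o(1)$ as long as either $n$ or $\|W\|_\infty$ is at most $Q'$.

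Fix a small $\mu>0$. If $s(\tau_2)\ge A+2\mu$, then (2.12) gives $n\le C\mu^{-1/2}$ for $s\le A+\mu$. Then $W$ stays bounded there, which is impossible. So $s(\tau_2)<A+2\mu$. It follows that $m(\tau_2)=\delta$, that is, $\tau_2=\tau_*$.

For $s\le A-\mu$, the function $W$ is bounded, so $m\le C_\mu\varepsilon<\delta$. Thus $s(\tau_*)>A-\mu$. Since $\tau_*$ does not depend on $\tau_1$, the limit follows. ∎

*Proof of Theorem 1.1.* We have $|u|+|\partial u|\le Cm(\cosh y)^{-3}$. If $A=\infty$, then $n=1$ and (2.6) never fails, which proves (i).

Let $A<\infty$. Since $\tau\le t+2M$, the preceding proof shows that $u$ is smooth and $|u|+|\partial u|\le C_\mu\varepsilon$ for $\varepsilon^2\ln(t+2M)\le A-\mu$. This is the lower bound in (ii), and it contains (1.3).

By Lemma 2.2, $|z(\tau_*,y_\varepsilon)|=\delta$ for some $y_\varepsilon\in K$. At this point $|u|+|\partial u|\ge c\delta$ and $t\le C\tau_*$. By uniqueness, $T_\varepsilon(\eta)\le C\tau_*$ whenever $\eta<c\delta$. ∎

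## §3. The upper bound on the lifespan and proof of Theorem 1.2

A nonzero solution $U(\theta)$ of (1.4) is called *ancient* if $(U,U')\to0$ as $\theta\to-\infty$. For $y\in K$, the solutions of (2.2) satisfy

$$
-C\le\frac d{d\theta}|z|^{-2}\le-c,\qquad \frac12\le\frac d{d\theta}\arg z\le2\qquad\text{in }0<|z|\le\delta.\tag{3.1}
$$

So the ancient orbits are parametrized by the point at which they first meet the circle $|z|=\delta$. We show that a solution which outlives Delort's bound comes close to each of them.

**Lemma 3.1.** *Suppose $\varepsilon^2\ln T_\varepsilon\ge A'>A$ along a sequence $\varepsilon\to0$. After passing to a subsequence, there is a maximum point $y_*$ of $\kappa a^2$ with the following property.*

*Let $U$ be any ancient solution for $\omega=\omega(y_*)$, and let $l\ge1$. Assume that, along $U$ on $(-\infty,\theta_1]$, the equation is strictly hyperbolic in the direction $\omega$. Then there are points $(t_\varepsilon,x_\varepsilon)$ with $\varepsilon^2\ln t_\varepsilon\to A$ such that*

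$$
u(t_\varepsilon+t,x_\varepsilon+x)\to U(\theta_1+\omega_0t+\omega_1x)
$$

*in $C^l$ near every compact segment of the line $\omega_0t+\omega_1x=0$.*

*Proof.* We use §2 with $N\ge l+5$ and write $s_*=s(\tau_*)$. Choose an interval $J$ with endpoints $y_\varepsilon$ and $y_\varepsilon'$ such that

$$
|z(\tau_*,y_\varepsilon)|=\delta,\qquad |z(\tau_*,y'_\varepsilon)|=\varepsilon^{3/2},\qquad |z(\tau_*,\cdot)|\ge\varepsilon^{3/2}\ \text{ on }J .
$$

*Step 1. The rays through $J$.* We claim that on $[\tau_1,\tau_*]\times J$

$$
|Z|^{-2}\le C_2\big(n^{-2}+(\varepsilon\tau_*)^{-1}\big).\tag{3.2}
$$

At $\tau_*$ we have $|Z|^{-2}\le(\varepsilon\tau_*)^{-1}$, and we argue backward by continuity.

Note that $n^2/(\varepsilon\tau_*)\le\varepsilon^{-3}$, and that $\varepsilon^{-3}\le\tau^{3\beta}$ when $n>1$. So (3.2) implies $(n/|Z|)^2\le2C_2\tau^{3\beta}$, and hence $\tau^{-1/4}(n/|Z|)^3\le\tau^{-1/8}$. By (2.11),

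$$
\partial_\tau|Z|^{-2}=-\frac{\varepsilon^2}\tau\big(k+O(m)\big)+O(\tau^{-1/8}\gamma n^{-2}).
$$

Integrating and using (2.12),

$$
|Z(\tau)|^{-2}=|Z(\tau_*)|^{-2}+k\,(s_*-s)+O\Big(\int_s^{s_*}m\,ds'\Big)+O\big(\tau^{-1/8}n(\tau)^{-2}\big).\tag{3.3}
$$

Since $s_*-s\le Cn^{-2}$, this improves (3.2) if $C_2$ is large. The claim follows.

By (2.12), $m\le C\varepsilon(s_*-s)^{-1/2}$. So (3.3) at $\tau_1$ reads $|Z(\tau_1,y)|^{-2}=k(y)A+o(1)$. In view of (2.5), $\kappa a^2\to1/A$ uniformly on $J$. Since $J$ is connected, along a subsequence it shrinks to a single maximum point $y_*$. As $k(y_*)\ge100/A$, we have $J\subset K$.

Furthermore, (2.10) gives $|\partial_\tau\arg Z|\le C\gamma$ on $[\tau_1,\tau_*]\times J$, and (2.12) gives

$$
\int_{\tau_1}^{\tau_*}\gamma\,d\tau\le\ln\tau_*+C+C\ln n(\tau_*)\le C\varepsilon^{-2}.
$$

At $\tau_1$ we have $|Z|\ge c$ and $|\partial_yZ|\le C$ on $J$. Therefore a continuous argument of $z(\tau_*,\cdot)$ oscillates by at most $C\varepsilon^{-2}$ on $J$.

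*Step 2. All phases occur.* For $y\in J$, follow the solution of (2.2) with initial value $z(\tau_*,y)$ until $|z|=\delta$. Let $\Theta(y)$ be its final argument, obtained by continuation from the argument in Step 1.

By (3.1), $\Theta$ is continuous. The travel time is $0$ at $y_\varepsilon$ and at least $c\varepsilon^{-3}$ at $y'_\varepsilon$. Hence

$$
\Theta(y'_\varepsilon)-\Theta(y_\varepsilon)\ge c\varepsilon^{-3}-C\varepsilon^{-2}>2\pi .
$$

So there is $\bar y\in J$ whose orbit $z^0(\theta)$ arrives at the point of the circle that belongs to $U$. By (3.1), its travel time $\bar\theta$ satisfies

$$
\bar\theta\le C\varepsilon^{-3},\qquad\int_0^{\bar\theta}|z^0|\,d\theta\le C\varepsilon^{-3/2}.
$$

*Step 3. The solution follows this orbit.* Use the coordinates $\theta=\tau-\tau_*$ and $X=\tau_*(y-\bar y)$ in the region

$$
0\le\theta\le\bar\theta,\qquad |X|\le\varepsilon^{-4}-2\theta .
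$$

This region lies in $\{t<T_\varepsilon\}$. The orbit $z^0$ corresponds to a solution $V^0(\theta)=(v^0,p^0,0)$ of (2.1) with the coefficients frozen at $(y,\tau^{-1})=(\bar y,0)$. Freezing changes the coefficients by $O(\varepsilon^{-4}/\tau_*)$.

Let $\mathcal D(\theta)$ be the $H^{l+2}$ norm of $V-V^0$ on the section at time $\theta$, with the weight $1+G_2$ on the $q$-component. By (2.8) and (2.9), $\mathcal D(0)\le\tau_*^{-1/4}$. The frozen linear part of (2.1) conserves energy, and the characteristic speeds are less than $2$ in modulus. As long as $\mathcal D$ is small, the ordinary energy inequality therefore gives

$$
\mathcal D'\le C_l\big(|z^0|+\mathcal D+\tau_*^{-1}\big)\mathcal D+\tau_*^{-1/2}.
$$

Since $\ln\tau_*\sim A\varepsilon^{-2}$, a continuity argument yields

$$
\mathcal D(\bar\theta)\le\tau_*^{-1/4}\exp(C_l\varepsilon^{-3/2})\to0 .
$$

Near the point $(\bar\theta,0)$, the coordinates $(\theta-\bar\theta,X)$ converge smoothly on compact sets to Lorentz coordinates with time function $\omega_0t+\omega_1x$. Continuous dependence over the remaining bounded time interval completes the proof. ∎

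For Theorem 1.2(a) we need one ancient solution that becomes large, and the stability of the resulting blowup.

**Lemma 3.2.** *Let $c_0>0$ and let $f$ be as in Theorem 1.2(a). The equation $U''+U=f(U)+c_0(U')^3$ has an ancient solution such that, along some sequence of times, $U$ is bounded and $|U'|\to\infty$.*

*Proof.* Let $\Phi(U)=\int_0^U(r-f(r))\,dr$ and $H=\frac12(U')^2+\Phi(U)$. Since $H'=c_0(U')^4$, the function $H$ is positive and strictly increasing along an ancient solution.

At a zero of $U'$, the value $\Phi(U)$ exceeds all its earlier values. So each turning point lies outside the range swept before, and each interval of monotonicity contains a passage through $U=0$. After any given time, each passage increases $H$ by at least a fixed amount. If there are infinitely many passages in forward time, the assertion holds.

Suppose that it fails for every ancient solution. Then each one is eventually monotone. Its limit $U_\infty\ne0$ is either infinite, or a zero of $\Phi'$ at which $U'\to0$. Since $\Phi$ is analytic, there are only countably many possible limits.

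There are uncountably many ancient orbits, so two of them have the same limit, say $U_\infty>0$. Their final parts are graphs $U'=\pi_1(U)$ and $U'=\pi_2(U)$ over $[0,U_\infty)$, with $0<\pi_1<\pi_2$. The function $\Delta=\pi_2^2-\pi_1^2>0$ satisfies

$$
\frac{d\Delta}{dU}=2c_0(\pi_2^3-\pi_1^3)\ge2c_0\Delta^{3/2}.
$$

It can neither tend to zero nor exist on a half-line, which is a contradiction. ∎

**Lemma 3.3.** *Let $P$ be a cubic form with $P(1,0)=\frac12$, let $f$ be smooth, and let $M_0>0$. There are $l$ and $M_1$ with the following property. Suppose $|U_0|\le M_0$ and $U_1\ge M_1$. If Cauchy data at $t=0$ are sufficiently close in $C^{l+1}([-1,1])$ to the constants $(U_0,U_1)$, then*

$$
u_{tt}-u_{xx}+u=P(u_t,u_x)+f(u)
$$

*has no smooth solution on $[0,1]\times[-1,1]$ with these data.*

*Proof.* Suppose it has one. Constants in this proof may depend on $P,f,M_0,l$. Write

$$
w_\pm=(u_t\pm u_x)^{-2}=w(1\pm r).
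$$

Then $P(u_t,u_x)=w^{-3/2}P_0(r)$, with $P_0$ smooth near $0$ and $P_0(0)=\frac12$. The equation becomes

$$
(\partial_t\mp\partial_x)w_\pm=g_\pm(r)+e_\pm,\qquad g_\pm=-2(1\pm r)^{3/2}P_0(r),\qquad e_\pm=2w_\pm^{3/2}(u-f(u)).\tag{3.4}
$$

Let $g_0,e_0$ be the half-sums and $g_1,e_1$ the half-differences of $g_\pm,e_\pm$. Then

$$
w_t=(wr)_x+g_0(r)+e_0,\qquad r_t=\frac{b+e_1-re_0}w-rr_x,\tag{3.5}
$$

where

$$
b=(1-r^2)w_x+g_1-rg_0,\qquad g_0=-1+O(r),\qquad g_1-rg_0=-\tfrac r2+O(r^2).
$$

Put $\sigma(t)=w(t,0)$. With suprema taken over $|x|\le2\sigma(t)$, define

$$
X_j=\sigma^{j-1}\sup|\partial_x^jw|,\qquad Y_j=\sigma^j\sup|\partial_x^jr|,\qquad B_0=\sup|b|,
$$

$$
\mathcal N=B_0+\sum_{j=2}^lX_j+\sum_{j=1}^lY_j .
$$

For a small $\mu$, assume that up to some time $|u|\le M_0+1$ on these intervals and

$$
\sigma+X_1+Y_0+\mathcal N\le\mu.\tag{3.6}
$$

Then $w=\sigma(1+O(\mu))$ and $d\sigma/dt=-1+O(\mu)$, so the intervals shrink faster than the speed of light. Since $2u_x=w_+^{-1/2}-w_-^{-1/2}$, we also have $\sigma^j|\partial_x^je_\pm|\le C\sigma$ for $j\le l$.

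Let a dot denote $\sigma\,d/dt$, in the sense of Dini derivatives, and let $\mathcal R$ stand for $C(\mu\mathcal N+\sigma)$. Differentiating (3.5) in $x$, we obtain for $1\le j<l$

$$
\dot X_j\le-(j-1)X_j+C(Y_j+Y_{j+1})+\mathcal R,\qquad \dot Y_j\le-(j-\tfrac12)Y_j+CX_{j+1}+\mathcal R.\tag{3.7}
$$

Indeed, every nonlinear term not involving $e_\pm$ contains $b$, a derivative of $r$, or a derivative of $w$ of order at least two.

Next, $b_t=(1-r^2)w_{xt}+(-\frac12+O(\mu))r_t$ and $\sigma r_t=b+O(\mathcal R)$. Hence

$$
\dot B_0\le-\tfrac12B_0+C(Y_1+Y_2)+\mathcal R .
$$

For the top order, let $H=\sigma^{l-1}\max_\pm\sup|\partial_x^lw_\pm|$. Then $X_l\le H\le C\mathcal N$ and $Y_l\le H+C\mu\mathcal N$. Differentiate (3.4) $l$ times and integrate along the characteristics. With $C_0=\max_\pm|g_\pm'(0)|$, which does not depend on $l$, this gives

$$
\dot H\le-(l-1)H+C_0Y_l+\mathcal R .
$$

Fix $l\ge C_0+2$, so that $\dot H\le-H+\mathcal R$.

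Consider the list $H,Y_{l-1},X_{l-1},Y_{l-2},\dots,X_2,Y_1,B_0$. Each entry is damped at a rate of at least $\frac12$. Up to $\mathcal R$, it is forced only by earlier entries. A linear combination $\mathcal N_*$ with rapidly decreasing positive weights is therefore comparable to $\mathcal N$ and satisfies, for small $\mu$,

$$
\dot{\mathcal N}_*\le-\tfrac14\mathcal N_*+C\sigma .
$$

Thus $\mathcal N$ and $\int(\mathcal N+\sigma)\sigma^{-1}dt$ are both at most $C(\mathcal N+\sigma)(0)$.

By (3.5) and (3.7), $\dot X_1+\dot Y_0\le C(\mathcal N+\sigma)$. So the left side of (3.6) stays below $C$ times its initial value, which is close to $U_1^{-2}$. Also $u$ changes by at most $C\int\sigma^{-1/2}dt\le C/U_1$.

For large $M_1$ this improves the assumptions, so they persist. Then $\sigma$ reaches zero before $t=1$. This is impossible, because $\partial u$ is bounded. ∎

*Proof of Theorem 1.2.* The lower bound was proved in §2. In each case suppose, for contradiction, that $\varepsilon^2\ln T_\varepsilon\ge A'>A$ along a sequence.

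(a) Take $y_*$ from Lemma 3.1. Here $\kappa=\frac34P(\omega)$, so $P(\omega(y_*))>0$. Pass to the Lorentz coordinates $(\omega_0t+\omega_1x,\ \omega_1t+\omega_0x)$ and multiply $u$ by a constant. The equation keeps its form, and now $P(1,0)=\frac12$.

Let $U$ be the solution given by Lemma 3.2. After replacing $u$ by $-u$ if necessary, there are $M_0$ and $\theta_1$ such that $|U(\theta_1)|\le M_0$ and $U'(\theta_1)\ge M_1$. Lemmas 3.1 and 3.3 give $T_\varepsilon\le t_\varepsilon+C$. This contradicts $\varepsilon^2\ln t_\varepsilon\to A$.

(b) We first construct $\tilde F$. Let $\psi=u_t+u_x$. For each of the finitely many maximum points $y$, fix an ancient solution $U_y$ of (1.4). Along it, $\psi=e^{-y}U_y'$.

By Sard's theorem, choose a small $\eta>0$ that is a regular value of all these functions. Up to the first time at which $\psi=\eta$, the wave $U_y$ is small, and at that time $U_y''>0$. Let $\chi$ be smooth with $0\le\chi\le1$, equal to $1$ on $(-\infty,\eta]$ and to $0$ on $[\eta+\eta',\infty)$. Set

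$$
\tilde F=\chi(\psi)F+(1-\chi(\psi))(1+u+\psi^2).
$$

This nonlinearity has the same $\kappa$, the same $A$ and the same maximum points as $F$. With $g=\omega_0\omega_1F_1+\omega_1^2F_2$, its plane wave equation is

$$
(1-\chi g)U''=\chi\,(F_0-U)+(1-\chi)(1+\psi^2).
$$

The function $U_y$ solves this equation until $\psi=\eta$. Near that state $g$ is small and $F_0-U>0$, so $U''$ has a positive lower bound independent of $\eta'$. For small $\eta'$, the continued wave therefore reaches $\psi>\eta+\eta'$ while it is still small.

Apply Lemma 3.1 to $\tilde F$. It gives $\psi(t_\varepsilon,x_\varepsilon)>\eta+\eta'$. Along the line $x+t=\text{const}$ issuing from this point, the equation reads $(\partial_t-\partial_x)\psi=1+\psi^2$. Hence $T_\varepsilon\le t_\varepsilon+\pi/2$, which is again a contradiction. ∎

## References

1. J.-M. Delort, *Minoration du temps d'existence pour l'équation de Klein–Gordon non-linéaire en dimension 1 d'espace*, Ann. Inst. H. Poincaré Anal. Non Linéaire 16 (1999), 563–591.
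2. J.-M. Delort, *Existence globale et comportement asymptotique pour l'équation de Klein–Gordon quasi linéaire à données petites en dimension 1*, Ann. Sci. École Norm. Sup. 34 (2001), 1–61; erratum, 39 (2006), 335–345.
3. B. Ding, I. Witt, H. Yin, *Blowup of classical solutions for a class of 3-D quasilinear wave equations with small initial data*, arXiv:1303.4225.
4. J. Guckenheimer, P. Holmes, *Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields*, Springer, 1983.
5. L. Hörmander, *Lectures on Nonlinear Hyperbolic Differential Equations*, Springer, 1997.
6. F. Hou, F. Tao, H. Yin, *Almost global solutions of 1D nonlinear Klein–Gordon equations with small weakly decaying initial data*, arXiv:2309.16213.
7. H. Huang, M. Ifrim, D. Tataru, *Enhanced lifespan bounds for 1D quasilinear Klein–Gordon flows*, arXiv:2602.08055.
8. M. Keel, T. Tao, *Small data blow-up for semilinear Klein–Gordon equations*, Amer. J. Math. 121 (1999), 629–669.
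9. S. Klainerman, *Global existence of small amplitude solutions to nonlinear Klein–Gordon equations in four space-time dimensions*, Comm. Pure Appl. Math. 38 (1985), 631–641.
10. H. Lindblad, A. Soffer, *A remark on asymptotic completeness for the critical nonlinear Klein–Gordon equation*, Lett. Math. Phys. 73 (2005), 249–258.
11. K. Moriyama, S. Tonegawa, Y. Tsutsumi, *Almost global existence of solutions for the quadratic semilinear Klein–Gordon equation in one space dimension*, Funkcial. Ekvac. 40 (1997), 313–333.
12. T. Ozawa, K. Tsutaya, Y. Tsutsumi, *Global existence and asymptotic behavior of solutions for the Klein–Gordon equations with quadratic nonlinearity in two space dimensions*, Math. Z. 222 (1996), 341–362.
13. I. Rodnianski, J. Speck, *On the nature of Hawking's incompleteness for the Einstein-vacuum equations: the regime of moderately spatially anisotropic initial data*, J. Eur. Math. Soc. 24 (2022).
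14. J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985), 685–696.
15. J. Speck, *Stable ODE-type blowup for some quasilinear wave equations with derivative-quadratic nonlinearities*, Anal. PDE 13 (2020).
16. A. Stingo, *Global existence and asymptotics for quasi-linear one-dimensional Klein–Gordon equations with mildly decaying Cauchy data*, arXiv:1507.02035.
17. H. Sunagawa, *Large time behavior of solutions to the Klein–Gordon equation with nonlinear dissipative terms*, J. Math. Soc. Japan 58 (2006), 379–400.
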